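\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}

\title{The sharp $L^p$ Sobolev inequality on the sphere\\ and on manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,g)$ be a closed $n$-dimensional Riemannian manifold with $\Ric\geqslant(n-1)g$, equipped with its normalized volume. For every $1<p<n$ we prove
$$\|v\|_{p^*}^{\theta}\leqslant\big(K_{n,p}\vol(\mathbb S^n)^{\frac1n}\big)^{\theta}\|\nabla v\|_p^{\theta}+\|v\|_p^{\theta},\qquad \theta=\min\Big\{p,\frac p{p-1}\Big\},$$
where $p^*=\frac{np}{n-p}$ and $K_{n,p}$ is the best Euclidean Sobolev constant. On the round sphere both constants are optimal. This determines the second best constant in Aubin's inequalities of 1976 and extends the sharp inequality of Aubin and Ilias from $p=2$ to all $p$. For $p\ne2$ the only extremals are constants. For $1<p<2$ we deduce the exact range of $\lambda$ in which the critical equation $\Delta_pu-\lambda u^{p-1}+u^{p^*-1}=0$ on the sphere has a minimizing solution, and we show that this solution is constant.
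\end{abstract}

\section{Introduction}\label{sec:intro}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geqslant2$. For $1<p<n$ put $p'=\frac p{p-1}$ and $p^*=\frac{np}{n-p}$. Norms on $M$ are normalized: $\|v\|_p^p=\fint_M|v|^p$. Consider the Sobolev inequality
\begin{equation}\label{AB}
\|v\|_{p^*}^\theta\leqslant A^\theta\|\nabla v\|_p^\theta+B\|v\|_p^\theta,\qquad v\in W^{1,p}(M).
\end{equation}
Constant functions force $B\geqslant1$. On the unit sphere $\mathbb S^n$, whose volume we denote by $\omega_n$, concentrating functions force $A\geqslant A_{n,p}$. Here
\begin{equation}\label{Anp}
A_{n,p}:=K_{n,p}\,\omega_n^{\frac1n}
=2n^{-\frac1p}\Big(\frac{p-1}{n-p}\Big)^{\frac1{p'}}
\bigg(\frac{\Gamma(\frac n2)\Gamma(1+\frac n2)}{\Gamma(\frac np)\Gamma(1+\frac n{p'})}\bigg)^{\frac1n},
\end{equation}
and $K_{n,p}$ is the best constant in the Sobolev inequality on $\mathbb R^n$. Aubin \cite{Aub76a} proved \eqref{AB} on $\mathbb S^n$ with $A=A_{n,p}$, $\theta=\min\{p,p'\}$ and some finite $B$. This leads to two basic questions in the theory of best constants \cite{DH02,Heb99}:
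\begin{itemize}
\item[(1)] Can the two lower bounds $A=A_{n,p}$ and $B=1$ be achieved at the same time on $\mathbb S^n$?
\item[(2)] If so, does the same inequality hold whenever $\Ric\geqslant(n-1)g$?
\end{itemize}
For $p=2$ the answers are affirmative, by Aubin \cite{Aub76b} and Ilias \cite{Ili83}; in that case the inequality on the sphere is conformally equivalent to the Euclidean one. The limiting case $p=1$ is an isoperimetric statement. To our knowledge, both questions have been open for all other $p$.

We give an affirmative answer to both for every $1<p<n$.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geqslant2$ with $\Ric\geqslant(n-1)g$. Let $1<p<n$ and $1\leqslant\theta\leqslant\min\{p,p'\}$. Then
\begin{equation}\label{main}
\|v\|_{p^*}^\theta\leqslant A_{n,p}^\theta\|\nabla v\|_p^\theta+\|v\|_p^\theta,\qquad v\in W^{1,p}(M).
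\end{equation}
If $p\neq2$, the inequality is strict for every nonconstant $v$.
\end{theorem}

For example, on the sphere with $1<p\leqslant2$ and $p<n$, the theorem says that
$$\Big(\int_{\mathbb S^n}|v|^{p^*}\Big)^{\frac p{p^*}}\leqslant K_{n,p}^p\int_{\mathbb S^n}|\nabla v|^p+\omega_n^{-\frac pn}\int_{\mathbb S^n}|v|^p.$$
The value $A_{n,p}$ also characterizes the sphere.

\begin{theorem}\label{thm:opt}
In the setting of Theorem \ref{thm:main}, let $A(M)$ be the least $A$ for which \eqref{AB} holds with $B=1$. Then
$$K_{n,p}\vol(M)^{\frac1n}\leqslant A(M)\leqslant A_{n,p},$$
and $A(M)=A_{n,p}$ if and only if $M$ is isometric to $\mathbb S^n$. Moreover, \eqref{main} fails on $\mathbb S^n$ for every exponent $\theta>\min\{2,p^*\}$.
\end{theorem}

Since $p^*\to p$ as $n\to\infty$, for $p\leqslant2$ the exponent $\theta=p$ is the largest one that is admissible in all dimensions. We do not decide whether \eqref{main} holds beyond Aubin's exponent, that is, for $\min\{p,p'\}<\theta\leqslant\min\{2,p^*\}$.

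Our starting point is the work of Ma, Wei, Wu and Zhu \cite{MWWZ26} on V\'eron's equation
\begin{equation}\label{eq}
\Delta_pu-\lambda u^{p-1}+u^{q-1}=0,\qquad \Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u).
\end{equation}
Under the same curvature assumption, for $1<p<2$ and $p<q<p^*$, they show that positive solutions are constant when $0<\lambda<S_{p,q}^{-1}$, with an explicit $S_{p,q}$. They deduce $\|v\|_q^p\leqslant S_{p,q}\|\nabla v\|_p^p+\|v\|_p^p$. Their constant tends to infinity as $q\to p^*$. Theorem \ref{thm:main} gives a constant that converges to the sharp critical one.

\begin{corollary}\label{cor}
Let $M$ be as in Theorem \ref{thm:main}, $1<p<2$ and $p<q\leqslant p^*$. Then
\begin{equation}\label{sub}
\|v\|_q^p\leqslant\frac{n(q-p)}{pq}A_{n,p}^p\|\nabla v\|_p^p+\|v\|_p^p,\qquad v\in W^{1,p}(M),
\end{equation}
with strict inequality for nonconstant $v$.
\end{corollary}

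The quotient associated with \eqref{eq} is $Q_\lambda[v]=(\|\nabla v\|_p^p+\lambda\|v\|_p^p)/\|v\|_q^p$. The next result reaches the critical exponent. Unlike the theorem of \cite{MWWZ26}, it concerns only solutions of low energy.

\begin{theorem}\label{thm:ground}
Let $M$ be as in Theorem \ref{thm:main}, $1<p<2$ and $p<q\leqslant p^*$.
\begin{itemize}
\item[\rm(i)] If $0<\lambda\leqslant\frac{pq}{n(q-p)}A_{n,p}^{-p}$, the only positive weak solution $u\in W^{1,p}(M)$ of \eqref{eq} with $\|u\|_q\leqslant\lambda^{\frac1{q-p}}$ is the constant $\lambda^{\frac1{q-p}}$.
\item[\rm(ii)] If $M=\mathbb S^n$ and $q=p^*$, then $\inf Q_\lambda=\min\{\lambda,A_{n,p}^{-p}\}$ for every $\lambda>0$. For $\lambda\leqslant A_{n,p}^{-p}$ the minimizers are exactly the nonzero constants. For $\lambda>A_{n,p}^{-p}$ there is no minimizer.
\end{itemize}
\end{theorem}

On a general closed manifold, \eqref{AB} with the optimal $A$ and some finite $B$ was proved by Hebey and Vaugon \cite{HV96} for $p=2$, and by Aubin and Li \cite{AL99} and Druet \cite{Dru99} for general $p$. The theorem in \cite{Dru99} allows $\theta=\min\{p,2\}$. Djadli and Druet \cite{DD01} studied the existence of extremals. These works rest on blow-up analysis and do not give the value of $B$ for $p\ne2$. For $p=2$, the sharp subcritical inequalities are due to Bidaut-V\'eron and V\'eron \cite{BV91} and, on the sphere, also to Beckner \cite{Bec93}; see \cite{NV22} for the rigidity of the optimal constant. The proofs in \cite{BV91,MWWZ26} use differential identities of Obata type. In \cite{MWWZ26} the term that absorbs the error has a coefficient proportional to $p^*-q$, so it is lost at the critical exponent.

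Our proof begins, as in \cite{Ili83}, with a reduction to one variable. We then compare the sphere with the metric $(1+|x|^{p'})^{-2}|dx|^2$ on $\mathbb R^n$, scaled to have the same volume. Matching concentric balls of equal volume sends the constants on the sphere to Euclidean extremals. The perimeters of these balls are compared through a second-order differential inequality, an idea that goes back to Bavard and Pansu \cite{BP86}. For $p>2$ the model balls have the smaller perimeter, and the theorem follows quickly. For $p<2$ we must reduce their perimeter by an explicit factor. We recover this loss from a strengthened radial Sobolev inequality, in which the energy grows only linearly in the slope once the slope exceeds that of the fundamental solution through the same point.

The following known results are used.
\begin{enumerate}
\item \textbf{The Euclidean inequality} \cite{Aub76a,Tal76}. If $U\in L^{p^*}(\mathbb R^n)$ and $\nabla U\in L^p(\mathbb R^n)$, then
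\begin{equation}\label{euc}
\|U\|_{L^{p^*}(\mathbb R^n)}\leqslant K_{n,p}\|\nabla U\|_{L^p(\mathbb R^n)}.
\end{equation}
Equality holds for $U=(1+|x|^{p'})^{-\frac{n-p}p}$.

\item \textbf{The isoperimetric inequality} \cite{BBG85}. Let $\kappa=(\int_0^\pi\sin^{n-1})^{-1}=\omega_{n-1}/\omega_n$. Define the isoperimetric profile $I$ of the sphere on $[0,1]$ by
$$I\Big(\kappa\int_0^t\sin^{n-1}\Big)=\kappa\sin^{n-1}t,\qquad0\leqslant t\leqslant\pi.$$
Suppose that $\Ric\geqslant(n-1)g$, and let $D\leqslant\pi$ be the diameter of $M$. Then every smooth domain of volume $s\vol(M)$ has perimeter at least $\gamma_DI(s)\vol(M)$, where
$$\gamma_D=\Big(\int_0^{\pi/2}\cos^{n-1}\Big/\int_0^{D/2}\cos^{n-1}\Big)^{\frac1n}\geqslant1.$$
With $1$ in place of $\gamma_D$, this is the L\'evy--Gromov inequality.

\item \textbf{Rearrangement} \cite{BM82,Ili83}. Let $v\in W^{1,p}(M)$, and let $w$ be the nonincreasing rearrangement of $|v|$ on $(0,1)$ with respect to normalized volume. Then $w$ is locally absolutely continuous and has the same Lebesgue norms as $v$. The preceding inequality and the coarea formula give
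\begin{equation}\label{PS}
\gamma_D\|Iw'\|_{L^p(0,1)}\leqslant\|\nabla v\|_p.
\end{equation}

\item \textbf{Maximal diameter} \cite{Che75}. If $\Ric\geqslant(n-1)g$ and $D=\pi$, then $M$ is isometric to $\mathbb S^n$.
\end{enumerate}

Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}. Theorem \ref{thm:opt} is proved in Section \ref{sec:opt}, and Corollary \ref{cor} and Theorem \ref{thm:ground} in Section \ref{sec:ground}.

\section{The sharp Sobolev inequality: proof of Theorem \ref{thm:main}}\label{sec:main}

Write $r=|x|$ for $x\in\mathbb R^n$, and set
$$\beta=\frac{n-p}{p-1},\qquad\rho=\frac\ell{1+r^{p'}},\qquad\tau=\frac{r^{p'}}{1+r^{p'}},\qquad W=r\rho,$$
where $\ell>0$ is fixed by $\int_{\mathbb R^n}\rho^n=\omega_n$. The function
$$s(r)=\frac1{\omega_n}\int_{B_r}\rho^n\,dx$$
is a diffeomorphism from $(0,\infty)$ onto $(0,1)$, so functions of $r$ may be viewed as functions of $s$. A dot denotes $r\frac d{dr}$, and a prime on such a function denotes $\frac d{ds}$. With $c:=1-p'\tau$, we have
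\begin{equation}\label{basic}
\dot\tau=p'\tau(1-\tau),\qquad\dot W=cW,\qquad\dot s=\kappa W^n,\qquad W^p=\ell^p\tau^{p-1}(1-\tau).
\end{equation}
In particular, $W\to0$ at both ends of $(0,1)$. Define
$$J=\kappa W^{n-1},\qquad H=\frac{\beta\tau}W.$$
Thus $\omega_nJ$ is the perimeter of $B_r$ in the metric $\rho^2|dx|^2$.

\begin{lemma}\label{lem:transfer}
Let $w\geqslant0$ be bounded, nonincreasing and locally absolutely continuous on $(0,1)$. Put
$$U(x)=\rho^{\frac{n-p}p}w(s(r)),\qquad a=J|w'|,\qquad b=Hw.$$
Then
\begin{equation}\label{transfer}
\int_{\mathbb R^n}U^{p^*}=\omega_n\int_0^1w^{p^*}ds,\qquad-U_r=\rho^{\frac np}(a+b),\qquad\frac{\beta U}r=\rho^{\frac np}\frac b\tau,
\end{equation}
and
\begin{equation}\label{parts}
\int_0^1\big(b^p+pb^{p-1}a\big)ds=A_{n,p}^{-p}\int_0^1w^p\,ds.
\end{equation}
\end{lemma}

\begin{proof}
The formulas \eqref{transfer} follow from $s_r=\rho J$ and $\rho_r=-p'\tau\rho/r$. Next, $JH^{p-1}=\kappa\beta^{p-1}W^{n-p}\tau^{p-1}$ vanishes at both ends of $(0,1)$. By \eqref{basic},
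$$(JH^{p-1})'=\beta^{p-1}W^{-p}\tau^{p-1}\big[n(1-\tau)-\beta\tau\big]=n\beta^{p-1}\ell^{-p}-H^p.$$
Integrate this over $(0,1)$. Since $U_0=\rho^{\frac{n-p}p}$ is extremal in \eqref{euc}, we find
$$n\beta^{p-1}\ell^{-p}=\int_0^1H^pds=\frac1{\omega_n}\int_{\mathbb R^n}|\nabla U_0|^p=K_{n,p}^{-p}\,\omega_n^{-\frac pn}=A_{n,p}^{-p}.$$
Hence $(JH^{p-1})'=A_{n,p}^{-p}-H^p$. Multiplying by $w^p$ and integrating by parts gives \eqref{parts}.
\end{proof}

To compare $J$ with the profile of the sphere, we introduce the factor
\begin{equation}\label{phi}
\phi(\tau)=\frac{1-\tau^{p-1}}{1-\tau}\quad\text{if }1<p<2,\qquad\qquad\phi\equiv1\quad\text{if }p\geqslant2.
\end{equation}
For $p<2$, $\phi(\tau)$ is the slope of a chord of the concave function $\tau^{p-1}$. It therefore decreases from $1$ to $p-1$ on $(0,1)$.

\begin{lemma}\label{lem:profile}
We have $\phi J\leqslant I$ on $(0,1)$. If $p\ne2$, the inequality is strict at every point.
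\end{lemma}

\begin{proof}
Put $m=\frac1{n-1}$ and $P=\phi J$.

\medskip\noindent\textbf{Step 1: reduction to a differential inequality.}
For a positive $C^2$ function $Z$ on $(0,1)$, let
$$\mathcal C[Z]=-m\kappa^{-2m}Z^{1+2m}Z''.$$
In terms of the radius $t$ of a spherical cap, $I'=(n-1)\cot t$ and $II''=-(n-1)/\sin^2t$. Hence $\mathcal C[I]=1$.

It suffices to show that $\mathcal C[P]\leqslant1$, with strict inequality when $p\ne2$. Indeed, $P$ and $I$ vanish at both endpoints. If $P\geqslant I$ somewhere in $(0,1)$, then $P-I$ attains a nonnegative maximum at an interior point. There $-P''\geqslant-I''>0$, and so
$$\mathcal C[P]\geqslant(P/I)^{1+2m}\geqslant1.$$
This is impossible if $\mathcal C[P]<1$, and it forces the maximum to be zero if $\mathcal C[P]\leqslant1$.

By \eqref{basic},
$$P'=\frac{(n-1)c\phi+\dot\phi}W,\qquad
P''=\frac{(n-1)\big[(\dot c-c^2)\phi+c\dot\phi\big]+\ddot\phi-c\dot\phi}{\kappa W^{n+1}}.$$
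Set $d=p'-2$. Then $c^2-\dot c=1+p'd\tau$, and we obtain
\begin{equation}\label{CP}
\mathcal C[P]=\phi^{2m}(F_1+mF_2),
\end{equation}
where
$$F_1=(1+p'd\tau)\phi^2-c\phi\dot\phi,\qquad F_2=\phi(c\dot\phi-\ddot\phi).$$
If $p\geqslant2$, this reads $\mathcal C[P]=1+p'd\tau$. Since $d\leqslant0$, with equality only for $p=2$, the lemma is proved in this case. From now on $1<p<2$.

\medskip\noindent\textbf{Step 2: an auxiliary function.}
Let $\varepsilon=p-1\in(0,1)$, so that $d=\frac{1-\varepsilon}\varepsilon>0$. Define $R=R(\tau)$ by
$$\frac1\phi=1+d\tau R.$$
We claim that
\begin{equation}\label{R}
R>1,\qquad\tau R\leqslant1,\qquad\varepsilon(R-1)+\tau R^2>1.
\end{equation}
The second inequality is the bound $\phi\geqslant\varepsilon$. For the others, write $\tau=e^{-2\xi}$, $y=(1-\varepsilon)\xi$ and $z=\varepsilon\xi$, with $\xi>0$. Then
$$R=\frac{e^{2y}-1}{2y}\cdot\frac{2z}{1-e^{-2z}}=e^\xi\,\frac{\sinh y}y\cdot\frac z{\sinh z}.$$
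Since $\frac{2z}{1-e^{-2z}}=z\coth z+z$, the first expression gives $R\geqslant(1+y)(1+z)\geqslant1+\xi$. Thus $\varepsilon(R-1)\geqslant z$. The second expression gives
$$\tau R^2\geqslant\frac{z^2}{\sinh^2z}\geqslant\frac1{\cosh^2z}=1-\tanh^2z>1-z.$$
This proves \eqref{R}.

\medskip\noindent\textbf{Step 3: bounds for $F_1$ and $F_2$.}
Differentiating $(1-\tau)\phi=1-\tau^\varepsilon$ gives $\dot\phi=p'\tau\phi-p\tau^\varepsilon$. As $p'-p=pd$, it follows that
$$\dot\phi=p(1+d\tau)\phi-p=-pd\tau(R-1)\phi,\qquad
\ddot\phi=p(1+d\tau)\dot\phi+pp'd\tau(1-\tau)\phi.$$
Using $2-p=\varepsilon d$, we compute
\begin{align*}
\frac{1-F_1}{\phi^2}&=(1+d\tau R)^2-1-p'd\tau-pd\tau(1-p'\tau)(R-1)\\
&=d\tau\Big[d\big(\varepsilon(R-1)+\tau R^2-1\big)+pp'\tau(R-1)\Big].
\end{align*}
By \eqref{R}, $F_1<1$. Similarly,
$$\frac{F_2}{\phi^2}=d\tau\Big[p\varepsilon(R-1)+p^2d\tau(R-1)+pp'(\tau R-1)\Big].$$
Here $p\varepsilon\leqslant2$, $p^2(R-1)\leqslant4(R-1)\leqslant R^2$ and $\tau R\leqslant1$. Therefore
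$$\frac{F_2}{\phi^2}\leqslant d\tau\big(2R+d\tau R^2\big)=\frac1{\phi^2}-1,$$
that is, $F_2\leqslant1-\phi^2$. Inserting both bounds in \eqref{CP} gives
$$\mathcal C[P]<\phi^{2m}\big(1+m(1-\phi^2)\big)\leqslant1.$$
The last step is the convexity inequality $X^{-m}\geqslant1+m(1-X)$ at $X=\phi^2$.
\end{proof}

For $p<2$ we need a stronger form of \eqref{euc} for radial functions. Its proof combines Picone's identity for the fundamental solution $r^{-\beta}$ (see \cite{AH98}) with the rising sun construction of F.~Riesz.

\begin{lemma}\label{lem:trunc}
Let $U\geqslant0$ be radial, nonincreasing and locally absolutely continuous in $r>0$. Assume that $U\leqslant C(1+r)^{-\beta}$ and $\nabla U\in L^p(\mathbb R^n)$. Put $\zeta=\min\{|U_r|,\beta U/r\}$. Then
$$K_{n,p}^{-p}\|U\|_{L^{p^*}(\mathbb R^n)}^p\leqslant\int_{\mathbb R^n}E,\qquad E:=p\zeta^{p-1}|U_r|-(p-1)\zeta^p.$$
\end{lemma}

\begin{proof}
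Let
$$N[U]=-p\Big(\frac{\beta U}r\Big)^{p-1}U_r-(p-1)\Big(\frac{\beta U}r\Big)^p=-\beta^{p-1}r^{1-n}\big(r^{n-p}U^p\big)_r.$$
The bound on $U$ implies that $U/r\in L^p(\mathbb R^n)$, and that $r^{n-p}U^p\to0$ as $r\to0$ and as $r\to\infty$. Hence $N[U]$ is integrable and $\int_{\mathbb R^n}N[U]=0$. Also $E\geqslant N[U]$. Indeed, equality holds where $|U_r|\geqslant\beta U/r$, and elsewhere $E=|U_r|^p\geqslant N[U]$ by Young's inequality.

Define
$$V(r)=r^{-\beta}\sup_{0<t\leqslant r}t^\beta U(t).$$
This function is locally absolutely continuous, and $U\leqslant V\leqslant C'(1+r)^{-\beta}$. At almost every $r$, one of the following holds.
\begin{itemize}
\item $(r^\beta V)_r=0$. Then $-V_r=\beta V/r$, so $|V_r|^p-N[V]=0$.
\item $(r^\beta V)_r>0$. Then $V=U$, because $r^\beta V$ is locally constant on $\{V>U\}$. Since $V-U$ has a minimum at such a point, $V_r=U_r$. It follows that $|U_r|<\beta U/r$ and $|V_r|^p-N[V]=E-N[U]$.
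\end{itemize}
In both cases $|V_r|\leqslant\beta V/r$. Thus $\nabla V\in L^p(\mathbb R^n)$ and $\int_{\mathbb R^n}N[V]=0$. Consequently,
$$\int_{\mathbb R^n}|\nabla V|^p=\int_{\mathbb R^n}\big(|V_r|^p-N[V]\big)\leqslant\int_{\mathbb R^n}\big(E-N[U]\big)=\int_{\mathbb R^n}E.$$
Apply \eqref{euc} to $V$ and use $U\leqslant V$.
\end{proof}

The last ingredient is a pair of pointwise inequalities. Each contains the integrand of \eqref{parts}.

\begin{lemma}\label{lem:point}
Let $a,b\geqslant0$.
\begin{itemize}
\item[\rm(i)] If $p\geqslant2$, then $(a+b)^{p'}\leqslant a^{p'}+(b^p+pb^{p-1}a)^{\frac1{p-1}}$.
\item[\rm(ii)] If $1<p<2$, $0<\tau<1$ and $\eta=\min\{a+b,b/\tau\}$, then
$$p\eta^{p-1}(a+b)-(p-1)\eta^p\leqslant\big(\phi(\tau)a\big)^p+b^p+pb^{p-1}a.$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Here $0<p'-1\leqslant1$. Jensen's inequality for the probability measure $p't^{p'-1}dt$ on $(0,1)$ gives
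$$(a+b)^{p'}-a^{p'}=b\int_0^1\Big(b+\frac at\Big)^{p'-1}p't^{p'-1}dt\leqslant b(b+pa)^{p'-1},$$
which is the assertion.

(ii) We first show that
\begin{equation}\label{G}
G(x):=p-1-px+x^p-(p-1)(1-x)^{p'}\geqslant0,\qquad0\leqslant x\leqslant1.
\end{equation}
With $\varepsilon=p-1$, we have $G'=pk$, where $k(x)=x^\varepsilon+(1-x)^{1/\varepsilon}-1$. The derivative $k'$ has the sign of
$$\varepsilon^2-x^{1-\varepsilon}(1-x)^{\frac{1-\varepsilon}\varepsilon}.$$
The product here is strictly log-concave on $(0,1)$ and vanishes at both endpoints. Since $k(0)=k(1)=0$, the successive signs of $k'$ are $+,-,+$. So $k$ is first positive and then negative. As $G(0)=G(1)=0$, this proves \eqref{G}.

The case $\eta=0$ of (ii) is trivial. If $\eta>0$, then $x:=b/\eta$ lies in $[\tau,1]$. The monotonicity of $\phi$ gives $1-x^{p-1}\leqslant\phi(\tau)(1-x)$. Put $Y=\eta^{p-1}(1-x)$. By \eqref{G} and Young's inequality,
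\begin{align*}
&p\eta^{p-1}(a+b)-(p-1)\eta^p-b^p-pb^{p-1}a\\
&\qquad=p\eta^{p-1}(1-x^{p-1})a-\eta^p\big(p-1-px+x^p\big)\\
&\qquad\leqslant pY\phi(\tau)a-(p-1)Y^{p'}\leqslant\big(\phi(\tau)a\big)^p.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $X,Y\geqslant0$, the quantity $(X^\theta+Y^\theta)^{1/\theta}$ is nonincreasing in $\theta$. We may therefore assume that $\theta=\min\{p,p'\}$. Let $w$ be the nonincreasing rearrangement of $|v|$. We claim that, with all norms taken on $(0,1)$,
\begin{equation}\label{oneD}
\|w\|_{p^*}^\theta\leqslant A_{n,p}^\theta\|\phi Jw'\|_p^\theta+\|w\|_p^\theta.
\end{equation}
The right-hand side is finite by \eqref{PS} and Lemma \ref{lem:profile}. By truncation and monotone convergence, it suffices to prove \eqref{oneD} for bounded $w$.

Let $U,a,b$ be as in Lemma \ref{lem:transfer}, and put $h=(b^p+pb^{p-1}a)^{1/p}$. By \eqref{parts},
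$$A_{n,p}\|h\|_p=\|w\|_p.$$
We have $b\leqslant h\in L^p$, and $a\in L^p$ because $\phi$ has a positive lower bound. Hence $\nabla U\in L^p(\mathbb R^n)$. Also $U\leqslant C(1+r)^{-\beta}$.

Suppose that $p\geqslant2$. Then \eqref{euc} and \eqref{transfer} give $\|w\|_{p^*}\leqslant A_{n,p}\|a+b\|_p$. By Lemma \ref{lem:point}(i) and the triangle inequality in $L^{p-1}$,
$$\|a+b\|_p^{p'}=\big\|(a+b)^{p'}\big\|_{p-1}\leqslant\big\|a^{p'}+h^{p'}\big\|_{p-1}\leqslant\|a\|_p^{p'}+\|h\|_p^{p'}.$$
This proves \eqref{oneD} with $\theta=p'$.

Suppose that $1<p<2$, and let $\eta=\min\{a+b,b/\tau\}$. By \eqref{transfer}, the function $\zeta$ of Lemma \ref{lem:trunc} equals $\rho^{n/p}\eta$. That lemma and Lemma \ref{lem:point}(ii) give
$$A_{n,p}^{-p}\|w\|_{p^*}^p\leqslant\int_0^1\big[p\eta^{p-1}(a+b)-(p-1)\eta^p\big]ds\leqslant\|\phi a\|_p^p+\|h\|_p^p.$$
This proves \eqref{oneD} with $\theta=p$.

Lemma \ref{lem:profile} and \eqref{PS} now yield
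\begin{equation}\label{chain}
\|\phi Jw'\|_p\leqslant\|Iw'\|_p\leqslant\gamma_D^{-1}\|\nabla v\|_p\leqslant\|\nabla v\|_p.
\end{equation}
Together with \eqref{oneD}, this is \eqref{main}.

Finally, suppose that $p\ne2$ and that equality holds in \eqref{main}. Then the first inequality in \eqref{chain} is an equality. Since $\phi J<I$, we get $w'=0$ almost everywhere, so $|v|$ is constant. Thus $\|v\|_{p^*}=\|v\|_p$, and equality in \eqref{main} forces $\nabla v=0$.
\end{proof}

\section{The optimality of the constants: proof of Theorem \ref{thm:opt}}\label{sec:opt}

We use the standard concentrating sequence. Take a nonnegative function in $C_c^\infty(\mathbb R^n)$ that is nearly extremal in \eqref{euc}, shrink its support by a dilation, and transfer it to $M$ in normal coordinates. A diagonal argument gives $v_j\geqslant0$ such that
\begin{equation}\label{conc}
\|v_j\|_{p^*}=1,\qquad K_{n,p}\vol(M)^{\frac1n}\|\nabla v_j\|_p\to1,\qquad\|v_j\|_p\to0.
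\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
\textbf{Step 1: the best constant.}
Testing with $v_j$ gives a lower bound for $A(M)$, while \eqref{oneD} and \eqref{chain} give an upper bound:
$$K_{n,p}\vol(M)^{\frac1n}\leqslant A(M)\leqslant\gamma_D^{-1}A_{n,p}\leqslant A_{n,p}.$$
On $\mathbb S^n$ the outer terms coincide. Conversely, if $A(M)=A_{n,p}$, then $\gamma_D=1$. Hence $D=\pi$, and $M$ is isometric to $\mathbb S^n$.

\medskip\noindent\textbf{Step 2: the exponent.}
Suppose that \eqref{main} holds on $\mathbb S^n$ with some $\theta>0$. We have $\|1+v_j\|_{p^*}^{p^*}\geqslant2$ and $\|1+v_j\|_p\to1$. Testing with $1+v_j$ therefore gives $2^{\theta/p^*}\leqslant2$, so $\theta\leqslant p^*$.

Next, let $\psi\not\equiv0$ be smooth with mean zero. As $\delta\to0$,
$$\|1+\delta\psi\|_{p^*}^\theta-\|1+\delta\psi\|_p^\theta=\frac\theta2(p^*-p)\delta^2\|\psi\|_2^2+o(\delta^2).$$
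The gradient term in \eqref{main} is of order $|\delta|^\theta$, so $\theta\leqslant2$. This classical obstruction is also the one used in \cite{MWWZ26} for $p>2$.
\end{proof}

\section{The minimizing solutions: proof of Theorem \ref{thm:ground}}\label{sec:ground}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\sigma=\frac{n(q-p)}{pq}\in(0,1]$, so that $\frac1q=\frac\sigma{p^*}+\frac{1-\sigma}p$. By the inequalities of H\"older and Young,
$$\|v\|_q^p\leqslant\sigma\|v\|_{p^*}^p+(1-\sigma)\|v\|_p^p.$$
Now apply Theorem \ref{thm:main} with $\theta=p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ground}]
(i) For $\lambda$ in the stated range, Corollary \ref{cor} gives
\begin{equation}\label{strict}
Q_\lambda[v]>\lambda=Q_\lambda[1]\qquad\text{for every nonconstant }v\in W^{1,p}(M).
\end{equation}
Testing \eqref{eq} with $u$ shows that $Q_\lambda[u]=\|u\|_q^{q-p}\leqslant\lambda$. Hence $u$ is constant, and \eqref{eq} determines its value.

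(ii) If $\lambda\leqslant A_{n,p}^{-p}$, the assertion is \eqref{strict} with $q=p^*$. If $\lambda>A_{n,p}^{-p}$, Theorem \ref{thm:main} gives
$$Q_\lambda[v]\geqslant A_{n,p}^{-p}+\big(\lambda-A_{n,p}^{-p}\big)\frac{\|v\|_p^p}{\|v\|_{p^*}^p}>A_{n,p}^{-p}\qquad\text{for every }v\ne0.$$
On the other hand, $Q_\lambda[v_j]\to A_{n,p}^{-p}$ by \eqref{conc}. So the infimum equals $A_{n,p}^{-p}$ and is not attained.
\end{proof}

\end{document}
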